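\documentclass{amsart}

\usepackage{amsmath, amsthm, amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{prb}[thm]{Problem}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Hyp}{\mathbb{H}}
\newcommand{\inv}{^{-1}}
\newcommand{\sm}{\smallsetminus}
\newcommand{\cd}{\operatorname{cd}_{\Q}}
\newcommand{\isom}{\operatorname{Isom}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\ff}{\mathbf{f}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bu}{\mathbf{u}}

\title[Measure equivalence of hyperbolic lattices]{Measure equivalence of hyperbolic lattices via random diagrams}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We use invariant random edge labellings to move chain homotopies from one group to another. Our main result is that lattices in $\isom(\Hyp^m)$ and $\isom(\Hyp^n)$ are measure equivalent only if $m=n$. The new case is when $m$ and $n$ are odd, so that all $\ell^2$-Betti numbers vanish. More generally, the first lattice measurably embeds into the second only if $m\leq n$.

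Along the way, we show that a virtually compact special group is an extension of a virtually nilpotent group by a kernel of the least rational dimension that the $\ell^2$-Betti numbers of its subgroups allow, and that the $\ell^2$-Betti numbers of every discrete subgroup of $\isom(\Hyp^n)$ vanish above degree $n/2$.
\end{abstract}

\maketitle

\section{Introduction}

We phrase our transfer arguments in the language of Thornton's Cayley diagrams \cite{Thornton}. An edge labelling that obeys the relations of a group $\Gamma$ is as good as an action of $\Gamma$. So, an invariant random labelling of this kind carries invariant constructions from $\Gamma$ over to whatever graph has been labelled. Thornton labels a Cayley graph of $\Gamma$, and uses this to lift colorings and matchings to the automorphism group of the graph. We will label the complete graph on a second group $\Lambda$, and we will lift chain homotopies.

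The question we have in mind is an old one in measured group theory. Does the measure equivalence class of a real hyperbolic lattice remember the dimension? For instance, can the fundamental groups of a closed hyperbolic $5$-manifold and a closed hyperbolic $7$-manifold have orbit equivalent free pmp actions? See \cite{Furman} for a survey of the classification of lattices up to measure equivalence.

If one of the two dimensions is even, Gaboriau's invariance theorem for $\ell^2$-Betti numbers answers the question \cite{Gaboriau}. If the measure equivalence is integrable, the rigidity theorem of Bader, Furman, and Sauer does \cite{BFS}. For odd dimensions $n\leq m$ and arbitrary measure equivalences, the best bound we know of comes from Gaboriau's ergodic dimension. This invariant is at most $n-1$ for lattices in $\isom(\Hyp^n)$ (see \cite{Gaboriau, CGMT}), and it is at least $(m+1)/2$ for lattices in $\isom(\Hyp^m)$ by the main result of \cite{GN}. So $m\leq 2n-3$, which isolates dimension $3$ and does not separate $5$ from $7$.

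\subsection{Statement of results}

We settle all of the remaining cases, and we do so for embeddings as well as equivalences.

\begin{thm}\label{thm:main}
For $m,n\geq 2$ and lattices $\Lambda<\isom(\Hyp^m)$ and $\Gamma<\isom(\Hyp^n)$, the following are equivalent:
\begin{enumerate}
\item $\Lambda$ measurably embeds into $\Gamma$
\item $\Lambda$ carries a $\Gamma$-diagram
\item $m\leq n$.
\end{enumerate}
In particular, $\Lambda$ and $\Gamma$ are measure equivalent if and only if $m=n$.
\end{thm}

A $\Gamma$-diagram is an invariant random labelling of the sort described above (Definition \ref{dfn:diagram}). The obstruction to finding one lies in the $\ell^2$-Betti numbers of subgroups.

\begin{thm}\label{thm:betti}
Suppose $\Gamma$ is a lattice in $\isom(\Hyp^n)$, $n\geq 2$, and $\Lambda$ is a countable group carrying a $\Gamma$-diagram.
\begin{enumerate}
\item For $i>n/2$, we have $\beta_i(\Lambda)=0$.
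\item If $n=2k$ and $\beta_k(\Lambda_0)>0$ for some $\Lambda_0\leq \Lambda$, then $\beta_k(\Lambda)>0$.
\end{enumerate}
\end{thm}

This applies to every discrete subgroup of $\isom(\Hyp^n)$, with no finiteness assumptions. So, it proves the action dimension conjecture of Davis and Okun \cite{DO} for isometric actions on $\Hyp^n$. It also gives the Singer conjecture for the fiber of any closed hyperbolic manifold that fibers over the circle.

Part (1) comes from a general fact about special groups.

\begin{thm}\label{thm:special}
For a virtually compact special group $\Gamma$ and $k\in\N$, the following are equivalent:
\begin{enumerate}
\item Every subgroup of $\Gamma$ has $\beta_i=0$ for $i>k$
\item There is a normal subgroup $N$ with $\Gamma/N$ virtually nilpotent and $\cd N\leq k$
\item Every countable group carrying a $\Gamma$-diagram has $\beta_i=0$ for $i>k$.
\end{enumerate}
\end{thm}

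The closest precedents for $(1)\Rightarrow(2)$ are the theorems of Kielak--Linton \cite{KL}, Fisher \cite{Fisher}, and Fisher--Klinge \cite{FK}, which build on \cite{Kielak} and lower the dimension by one. The rings of series we use go back to Eizenbud--Lichtman \cite{EL} and also appear in \cite{FK}. The trick of splitting a coinduced module into two half-infinite parts is Fisher's. What is new is that we can repeat this trick indefinitely, because the error terms are controlled by the walls of a cube complex.

\subsection{Notation and conventions}

Modules are left modules over rational group rings. We write $\cd$ for rational cohomological dimension and $\beta_i$ for the $i^{th}$ $\ell^2$-Betti number. Standard facts about these numbers and about von Neumann dimension are in \cite{Luck}. Bold letters denote random variables.

A countable group $\Lambda$ \textbf{measurably embeds} into $\Gamma$ if the two groups have commuting, free, measure preserving actions on a nonzero standard $\sigma$-finite measure space, both actions have measurable fundamental domains, and the one for $\Gamma$ has finite measure. If both have finite measure, the groups are \textbf{measure equivalent}. Left and right multiplication show that a discrete subgroup of a Lie group measurably embeds into any lattice in that group, and that any two lattices in it are measure equivalent.

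We call the hyperplanes of a cube complex \textbf{walls}, and we save the word hyperplane for $\Hyp^n$. A \textbf{special} complex is a compact connected nonpositively curved cube complex with a local isometry to the Salvetti complex of a finitely generated right-angled Artin group. A group is virtually compact special if it has a finite index subgroup which is the fundamental group of such a complex. Background is in \cite{HW}.

\section{Special groups and dimension}

Throughout this section $X$ is a special complex, $A$ is the corresponding Artin group, and $\Gamma=\pi_1X\leq A$. We first cut $X$ into finitely many pieces. Next, we turn the vanishing of their $\ell^2$-Betti numbers into a statement about power series. Last, we put the pieces back together.

\subsection{Pieces}

Call the standard generators of $A$ \textbf{colors}. The map to the Salvetti complex gives each edge of $X$ a color and a direction. Parallel edges of a cube agree, and non-parallel edges of a cube have different colors. So, the walls of any one color are disjoint, embedded, and two-sided, and each is a special complex in the remaining colors.

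\begin{dfn}
The \textbf{strata} of $X$ are $X$, its walls, their walls, and so on. For a stratum $Z$ and a set of colors $J$, let $Z\sm J$ be the union of the cubes of $Z$ with no edge colored from $J$. A \textbf{piece} is a component of some $Z\sm J$. Strata other than $X$, and the pieces that come from them, are \textbf{proper}.
\end{dfn}

There are finitely many pieces. Each piece $Y$ is locally convex in $X$, so it is aspherical and its fundamental group embeds in $\Gamma$. We fix a representative $\Gamma_Y$ of the resulting conjugacy class of subgroups. We need two properties.
\begin{enumerate}
\item[(P1)] If the color $v$ does not occur in $Y$, then $\Gamma_Y$ is conjugate in $A$ into the subgroup generated by the other colors. Indeed, $Y$ can be pushed off the walls that contain it without changing the colors of its edges.
\item[(P2)] If $v$ occurs in $Y$, then $Y$ is a finite graph of spaces. The vertex spaces are the components of $Y\sm\{v\}$, and the edge spaces are the walls of $Y$ of color $v$. All of these are pieces in which $v$ does not occur, and the edge spaces are proper.
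\end{enumerate}

\begin{dfn}
For $0\leq j\leq k$, we say $X$ has \textbf{type} $(k,j)$ if $\beta_i(\Gamma)=0$ for $i>k$, and $\beta_i(\Gamma_Z)=0$ for $i>j$ whenever $Z$ is a proper stratum. In this case, set $k_Y=j$ for proper pieces $Y$ and $k_Y=k$ for the others.
\end{dfn}

The next argument is familiar from the work of Okun and Schreve on hierarchies \cite{OS}.

\begin{lem}\label{lem:pieces}
If $X$ has type $(k,j)$, then $\beta_i(\Gamma_Y)=0$ for every piece $Y$ and every $i>k_Y$.
\end{lem}
\begin{proof}
We induct on $|J|$, for all strata at once. The case $J=\emptyset$ is the hypothesis. Let $Y$ be a component of $Z\sm J$ and $v$ a color occurring in $Y$. The Mayer--Vietoris sequence for (P2) gives
\[\sum_{Y'}\beta_i(\Gamma_{Y'})\leq \beta_i(\Gamma_Y)+\sum_{Y''}\beta_i(\Gamma_{Y''}),\]
where $Y'$ ranges over the vertex spaces and $Y''$ over the edge spaces. Each $Y''$ is a component of $Z'\sm J$ for some wall $Z'$ of $Z$. So, the right side vanishes for $i>k_Y$.
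\end{proof}

\subsection{Orders and series}

We want a central series for $\Gamma$ in which every step is tied to one color.

\begin{lem}\label{lem:magnus}
There are normal subgroups $\Gamma=N_0\geq N_1\geq\cdots$ with trivial intersection, homomorphisms $\chi_l:N_l\rightarrow\Z$, and colors $v_l$ so that
\begin{enumerate}
\item $\chi_l$ has kernel $N_{l+1}$ and is invariant under conjugation by $\Gamma$
\item $\chi_l$ vanishes on $N_l\cap\Gamma_Y$ whenever $v_l$ does not occur in the piece $Y$.
\end{enumerate}
\end{lem}
\begin{proof}
Consider integral power series in variables $x_v$, where two variables commute exactly when the corresponding colors do. The Magnus map $v\mapsto 1+x_v$ embeds $A$ in the units of this ring \cite{DK}. List the nonconstant monomials as $M_0,M_1,\ldots$ in order of nondecreasing degree. Let $\chi_l(g)$ be the coefficient of $M_l$ in $g$, and let $A_l\subseteq A$ be the set where $\chi_0,\ldots,\chi_{l-1}$ vanish.

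The elements congruent to $1$ modulo terms of degree at least $d$ form a normal subgroup, and on this subgroup the degree $d$ part is additive and conjugation invariant. So, $A_l$ is a normal subgroup and $\chi_l$ is a conjugation invariant homomorphism on it. Set $N_l=\Gamma\cap A_l$, and let $v_l$ be any color whose variable appears in $M_l$. The subgroup generated by the other colors has no terms involving this variable, so (2) follows from (P1).
\end{proof}

A sequence of signs $\epsilon\in\{+,-\}^\N$ gives a bi-invariant order $<_\epsilon$ on $\Gamma$, where $g\in N_l\sm N_{l+1}$ is positive if $\epsilon_l\chi_l(g)>0$. In the same way, a finite sequence $\epsilon=(\epsilon_0,\ldots,\epsilon_{r-1})$ orders the nilpotent group $\Gamma/N_r$.

Recall Neumann's lemma \cite{Neumann}. If $S$ and $T$ are well-ordered subsets of a bi-ordered group, then $ST$ is well-ordered, and each element has only finitely many factorizations $st$. If $S$ consists of positive elements, then $\bigcup_t S^t$ is well-ordered, and each element lies in only finitely many $S^t$. So, for a bi-ordered group $\Delta$, the formal sums with well-ordered support form a division ring $\Q((\Delta))$. This ring computes $\ell^2$-Betti numbers:

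\begin{thm}[{\cite{Hughes, JL}}]\label{thm:hughes}
If $\Delta$ is a countable bi-ordered group, then the von Neumann rank of any finite matrix over $\Q\Delta$ equals its rank over $\Q((\Delta))$.
\end{thm}

In more detail, bi-ordered groups are locally indicable, so the Linnell ring of $\Delta$ is a Hughes-free division ring by \cite{JL}. The division closure of $\Q\Delta$ in $\Q((\Delta))$ is also Hughes-free, and such rings are unique by \cite{Hughes}.

\begin{dfn}
For $\Delta\leq\Gamma$ and $\epsilon\in\{+,-\}^r$, let $R_\epsilon(\Delta)$ be the ring of formal sums $\sum_{g\in\Delta}a_gg$, $a_g\in\Q$, whose support meets each coset of $N_r$ in a finite set and has $<_\epsilon$-well-ordered image in $\Gamma/N_r$.
\end{dfn}

\begin{lem}\label{lem:depth}
If $X$ has type $(k,j)$, then there is some $r$ so that, for every piece $Y$, every $\epsilon\in\{+,-\}^r$, and every $R_\epsilon(\Gamma_Y)$-module $W$,
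\[H^i(\Gamma_Y,W)=0\quad\mbox{for }i>k_Y.\]
\end{lem}
\begin{proof}
Fix $Y$ and an infinite sequence $\epsilon$. Write $R_r$ for the ring attached to $\Gamma_Y$ and the first $r$ signs of $\epsilon$. These form an increasing sequence of subrings of $\Q((\Gamma_Y))$. We claim that their union $R$ is a division ring.

Take a nonzero $x\in R_r$. The support of $x$ has finitely many elements in the least coset of $N_r$ that it meets, and these are distinct modulo $N_{r'}$ for some $r'\geq r$. So, $x=ag(1-y)$ with $a\in\Q^\times$, $g\in\Gamma_Y$, and $y\in R_{r'}$ supported on elements whose images in $\Gamma/N_{r'}$ are positive. By Neumann's lemma, $\sum_t y^t\in R_{r'}$. This proves the claim.

Let $C$ be the rational cellular chain complex of the universal cover of $Y$. It is a finite free resolution of $\Q$ over $\Q\Gamma_Y$. By Lemma \ref{lem:pieces} and Theorem \ref{thm:hughes}, $R\otimes_{\Q\Gamma_Y} C$ is exact in degrees above $k_Y$. Since $R$ is a division ring, there are matrices $h_i$ over $R$ with
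\[\partial h_i+h_{i-1}\partial=1\quad\mbox{for }i>k_Y.\]
Their entries all lie in some $R_r$. They then show that $H^i(\Gamma_Y,W)=0$ for $i>k_Y$ and every $R_r$-module $W$.

The set of $\epsilon\in\{+,-\}^\N$ for which a given $r$ has this property is open, and it increases with $r$. By compactness, one $r$ works for all $\epsilon$. Take the maximum over the finitely many pieces.
\end{proof}

\subsection{Lowering the dimension}

Suppose $X$ has type $(k,j)$, and fix $r$ as in Lemma \ref{lem:depth}. Set $N=N_r$, $Q=\Gamma/N$, and $Q_l=N_l/N$. For an $N$-module $V$, the coinduced module is
\[\widehat V=\{\phi:\Gamma\rightarrow V : \phi(\gamma g)=g\inv\phi(\gamma)\mbox{ for all }\gamma\in\Gamma,\ g\in N\},\]
with $\Gamma$ acting by left translation. We view the support of $\phi$ as a subset of $Q$. Shapiro's lemma says $H^*(N,V)=H^*(\Gamma,\widehat V)$. We'll compute the right side by restricting supports, one level at a time.

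\begin{dfn}
For $l<r$, a set $S\subseteq Q$ is \textbf{bounded below at level} $l$ if $\chi_l$ is bounded below on $q\inv S\cap Q_l$ for each $q\in Q$. Boundedness above is defined in the same way.

For a word $w\in\{+,-,0,*\}^r$, let $V[w]\subseteq\widehat V$ consist of the elements whose support is bounded below at level $l$ when $w_l=+$, bounded above when $w_l=-$, and bounded on both sides when $w_l=0$. There is no condition when $w_l=*$. Write $z(w)$ for the number of zeros in $w$.
\end{dfn}

Each $V[w]$ is a $\Gamma$-submodule, and $V[*\cdots*]=\widehat V$. If $\epsilon\in\{+,-\}^r$, then $V[\epsilon]$ consists of the elements with $<_\epsilon$-well-ordered support. Indeed, a set which fails one of the conditions contains a strictly decreasing sequence. In a set which satisfies them all, a nonincreasing sequence eventually stays in one coset of $Q_1$, then in one coset of $Q_2$, and so on until it is constant. By Neumann's lemma, $V[\epsilon]$ is therefore an $R_\epsilon(\Gamma)$-module.

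The point of the next proposition is that each zero costs at most one degree.

\begin{prop}\label{prop:words}
For every $N$-module $V$ and every word $w$,
\[H^i(\Gamma,V[w])=0\quad\mbox{for }i>\max\bigl(k,\,j+z(w)\bigr).\]
\end{prop}
\begin{proof}
First suppose $w$ has no stars. Let $I=\{v_l:w_l=0\}$. We show by induction on $t$ that, if at most $t$ colors from $I$ occur in a piece $Y$, then
\[H^i(\Gamma_Y,V[w])=0\quad\mbox{for }i>\max(k_Y,\,j+t).\]
Taking $Y=X$ and $t=z(w)$ will finish this case.

Suppose $t=0$. We have $V[w]=\bigcap_\epsilon V[\epsilon]$, where $\epsilon$ ranges over all ways of replacing the zeros of $w$ by signs. By Lemma \ref{lem:magnus}(2), $\Gamma_Y$ does not meet $N_l\sm N_{l+1}$ when $w_l=0$. So, all of these orders $<_\epsilon$ agree on the image of $\Gamma_Y$ in $Q$, and the rings $R_\epsilon(\Gamma_Y)$ are all the same. This ring acts on each $V[\epsilon]$ by the same formula, so it acts on $V[w]$. Now apply Lemma \ref{lem:depth}.

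For the inductive step, we may assume some $v\in I$ occurs in $Y$. Then (P2) gives an exact sequence
\[\bigoplus_{Y''}H^{i-1}(\Gamma_{Y''},V[w])\rightarrow H^i(\Gamma_Y,V[w])\rightarrow\bigoplus_{Y'}H^i(\Gamma_{Y'},V[w]).\]
At most $t-1$ colors from $I$ occur in each $Y'$ and $Y''$. We have $k_{Y'}=k_Y$ and $k_{Y''}=j$. So, both outer terms vanish when $i>\max(k_Y,j+t)$.

For general $w$, we induct on the number of stars. Suppose $w_l=*$, and let $w^+,w^-,w^0$ be the words obtained by replacing this star with $+,-,0$. The antidiagonal map and the sum give an exact sequence
\begin{equation}\label{eq:split}
0\rightarrow V[w^0]\rightarrow V[w^+]\oplus V[w^-]\rightarrow V[w]\rightarrow 0.
\end{equation}
To see that the sum is onto, pick a set $T$ of representatives for $Q/Q_l$, and let
\[P=\{qx: q\in T,\ x\in Q_l,\ \chi_l(x)\geq 0\}.\]
At level $l$, $P$ is bounded below and its complement is bounded above. Shrinking a support preserves the conditions at all other levels. So, we can split any $\phi\in V[w]$ into its parts on and off of $P$.

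Thus $H^i(\Gamma,V[w])$ sits in an exact sequence between $H^i(\Gamma,V[w^+]\oplus V[w^-])$ and $H^{i+1}(\Gamma,V[w^0])$. Since $z(w^\pm)=z(w)$ and $z(w^0)=z(w)+1$, both of these vanish.
\end{proof}

\begin{cor}\label{cor:drop}
We have $\cd N\leq k$. If $j<k$, then in addition the map
\[\bigoplus_{\epsilon\in\{+,-\}^r}H^k(\Gamma,V[\epsilon])\rightarrow H^k(\Gamma,\widehat V)\]
is onto for every $N$-module $V$.
\end{cor}
\begin{proof}
The first statement is the case $w=*\cdots*$ of the proposition. For the second, suppose $w$ has no zeros and $w_l=*$. Then $z(w^0)=1$ and $j+1\leq k$, so $H^{k+1}(\Gamma,V[w^0])=0$. By (\ref{eq:split}), every class in $H^k(\Gamma,V[w])$ is a sum of classes coming from $V[w^+]$ and $V[w^-]$. Start from $w=*\cdots*$ and remove the stars one by one.
\end{proof}

\section{Diagrams and lifting lemmas}

We now transfer Corollary \ref{cor:drop} from $\Gamma$ to groups that carry a $\Gamma$-diagram. Each half of the corollary gets its own lifting lemma.

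\subsection{Diagrams}

In a Cayley diagram as defined in \cite{Thornton}, each generator appears once at each vertex, and the labels along a path multiply to the identity exactly when the path is closed. We drop the first requirement and relax the second by a finite amount. The result is essentially a randembedding in the sense of Monod \cite{Monod}.

\begin{dfn}\label{dfn:diagram}
Let $\Gamma$ and $\Lambda$ be countable groups. A $\Gamma$-\textbf{diagram} on $\Lambda$ is a random labelling $\bc:\Lambda^2\rightarrow\Gamma$ whose law is invariant under left translation by $\Lambda$, and so that almost surely
\begin{enumerate}
\item $\bc(x,y)\bc(y,z)=\bc(x,z)$ for all $x,y,z$
\item for each $x$, there are only finitely many $y$ with $\bc(x,y)=e$.
\end{enumerate}
\end{dfn}

\begin{prop}\label{prop:diagrams}
If $\Lambda$ measurably embeds into $\Gamma$, then $\Lambda$ carries a $\Gamma$-diagram. And, if $\Lambda$ carries a $\Delta$-diagram and $\Delta$ carries a $\Gamma$-diagram, then $\Lambda$ carries a $\Gamma$-diagram.
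\end{prop}
\begin{proof}
Let $D$ be a finite measure fundamental domain for $\Gamma$, and pick $\omega\in D$ at random. Define $g(x)\in\Gamma$ by $x\inv\omega\in g(x)D$, and set $\bc(x,y)=g(x)\inv g(y)$. This depends only on the $\Gamma$-orbit of $\omega$, and $\Lambda$ preserves the finite measure on the space of $\Gamma$-orbits. So, $\bc$ is invariant. The function $\omega\mapsto\#\{y:y\inv\omega\in D\}$ is $\Lambda$-invariant, and its integral over a fundamental domain for $\Lambda$ is the measure of $D$. So, it is finite almost everywhere, which gives (2).

For the second statement, take independent diagrams $\bc$ on $\Lambda$ and $\mathbf d$ on $\Delta$, and label $(x,y)$ with $\mathbf d\bigl(\bc(e,x),\bc(e,y)\bigr)$.
\end{proof}

It's convenient to trade a diagram for a map. Let $\Omega=\Gamma\times\N$, with $\Gamma$ acting on the first coordinate.

\begin{dfn}
A \textbf{chart} for $\Lambda$ is a random injection $\ff:\Lambda\rightarrow\Omega$, defined on a pmp $\Lambda$-space $\Xi$, so that for some measurable cocycle $\alpha:\Lambda\times\Xi\rightarrow\Gamma$,
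\[\ff_{\lambda\xi}(\lambda x)=\alpha(\lambda,\xi)\,\ff_\xi(x).\]
\end{dfn}

Every $\Gamma$-diagram gives a chart. Use iid labels on $\Lambda$ to enumerate each of the finite fibers of $x\mapsto\bc(e,x)$, and send the $t^{th}$ point in the fiber over $\gamma$ to $(\gamma,t)$. The cocycle is $\bc(\lambda\inv,e)$. Note that a chart for $\Lambda$ restricts to a chart for any subgroup.

If $\bu$ is an independent random point in a pmp $\Gamma$-space, we can enlarge $\Xi$ to the skew product with action $\lambda(\xi,u)=(\lambda\xi,\alpha(\lambda,\xi)u)$. Any structure on $\Lambda$ which is built from $(\ff,\bu)$ by a $\Gamma$-invariant rule is then $\Lambda$-equivariant. This is an analogue of the lifting principle of \cite{Thornton} in our setting.

For example, there is an equivariant retraction $\br:\Omega\rightarrow\Lambda$ with $\br\circ\ff=\mathrm{id}$. Fix an enumeration of $\Omega$. If $(\gamma,t)$ is not in the image of $\ff$, set $\br(\gamma,t)=\ff\inv(\gamma\omega)$ for the first $\omega$ with $\gamma\omega$ in the image.

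\subsection{Chains and dimension}

For a set $S$, let $C_i(S)$ be the rational vector space on the simplices $\sigma=(\sigma_0,\ldots,\sigma_i)\in S^{i+1}$, with the usual boundary map. Functions between sets, such as $\ff$ and $\br$, induce chain maps.

For a finite symmetric set $F\subseteq\Lambda$ containing $e$, let $K^i_F$ be the set of $\sigma\in\Lambda^{i+1}$ with $\sigma_a\inv\sigma_b\in F$ for all $a,b$. Let $Z_i(F)\subseteq\ell^2(K_F^i)$ be the space of cycles and $B_i(F)$ the closure of $\partial\ell^2(K_F^{i+1})$. The Cheeger--Gromov formula \cite{CG} can be written as
\begin{equation}\label{eq:CG}
\beta_i(\Lambda)=\sup_F\inf_{F'\supseteq F}\Bigl(\dim\overline{Z_i(F)+B_i(F')}-\dim B_i(F')\Bigr).
\end{equation}

We also need random subspaces. If $K$ is a free $\Lambda$-set with finitely many orbits, an equivariant random closed subspace $U\subseteq\ell^2(K)$ has dimension
\[\dim U=\sum_{\sigma\in\Lambda\backslash K}\mathbb E\langle P_U\delta_\sigma,\delta_\sigma\rangle.\]
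This is the dimension attached to the finite von Neumann algebra of bounded equivariant random operators, so it has the usual properties. It is faithful and additive. A bounded equivariant operator doesn't increase it, and an injective one preserves it. The \textbf{density} of an equivariant random subset $B\subseteq K$ is $\dim\ell^2(B)$. In particular, the elements of $U$ that vanish on $B$ form a subspace whose codimension is at most the density of $B$.

For the rest of this section, $N$ is a normal subgroup of $\Gamma$ so that $Q=\Gamma/N$ is amenable and $\cd N\leq k$, and $\ff$ is a chart for $\Lambda$. Write $\bar\ff:\Lambda\rightarrow Q$ for the composition of $\ff$ with the projection $\Omega\rightarrow Q$. The two assumptions on $N$ give us two tools.

First, $C_*(\Omega)$ is a free resolution of $\Q$ over $\Q N$, and $C_k(\Omega)/\partial C_{k+1}(\Omega)$ is projective. So, there are $N$-maps $s_i:C_i(\Omega)\rightarrow C_{i+1}(\Omega)$, for $i\geq k$, with
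\[\partial s_i+s_{i-1}\partial=1\quad\mbox{for }i>k.\]
For $q=\gamma N\in Q$ and $i\geq k$, set
\[s_i^q=\gamma s_i\gamma\inv,\qquad \theta_i^q=1-\partial s_i^q.\]
These are $N$-maps which depend only on $q$, and $\theta_i^q\partial=0$.

Say an $\ell^2$-chain on $\Omega$ is \textbf{tame} if it is supported on finitely many $N$-orbits of simplices. On finitely many orbits, an $N$-map $C_i(\Omega)\rightarrow C_{i'}(\Omega)$ is a finite matrix over $\Q N$, and hence a bounded operator. So, $N$-maps extend to tame chains, and identities between them continue to hold. We say a chain $z$ on $\Lambda$ is tame if $\ff z$ is. This means that there are a finite set $\mathcal O$ of $\Gamma$-orbits and a finite $T\subseteq Q$ so that every $\sigma$ in the support of $z$ has $\Gamma\ff\sigma\in\mathcal O$ and $\bar\ff(\sigma_0)\in T$.

Second, we can tile $Q$. Let $\bu$ be an iid uniform $[0,1]$-labelling of $Q$, independent of $\ff$. Given a finite nonempty $\Phi\subseteq Q$, let $\bt(q)$ be the point of $q\Phi$ with the least label. The map $\bt:Q\rightarrow Q$ is equivariant and finite-to-one, and
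\[\mathbb P\bigl(\bt(q)\neq\bt(qx)\bigr)\leq|\Phi\,\triangle\, x\Phi|/|\Phi|.\]
So, if $S\subseteq Q$ is a random finite set depending only on $\ff$, we can choose $\Phi$ to make $\bt$ constant on $S$ with probability as close to $1$ as we like.

\subsection{Lifting lemmas}

The first lemma is a rational variant of Gaboriau's theorem that $\ell^2$-Betti numbers vanish above the approximate dimension \cite{Gaboriau}.

\begin{lem}\label{lem:lift1}
Let $i\geq k$. Suppose that, almost surely, $\theta^q_i\ff z=0$ for all $q\in Q$, all $F$, and all tame $z\in Z_i(F)$. Then $\beta_i(\Lambda)=0$. In particular, $\beta_i(\Lambda)=0$ for every $i>k$.
\end{lem}
\begin{proof}
The last sentence follows from the rest, since $\theta_i^q=s^q_{i-1}\partial$ when $i>k$.

Fix $F$ and $\eta>0$. For $\sigma\in K^i_F$, let $p(\sigma)=\bt\bar\ff(\sigma_0)$ and $D\sigma=s_i^{p(\sigma)}\ff\sigma$. Given a finite set $\mathcal O$ of $\Gamma$-orbits, a number $L$, and a finite set $E$ with $F\subseteq E\subseteq\Lambda$, call $\sigma$ \textbf{good} if
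\begin{enumerate}
\item $\bt\bar\ff$ is constant on the vertices of $\sigma$
\item $\Gamma\ff\sigma\in\mathcal O$
\item $\|D\sigma\|_1\leq L$, and $\br$ sends every vertex of every simplex of $D\sigma$ into $\sigma_0E$.
\end{enumerate}
Choose $\Phi$ first, and then $\mathcal O$, $L$, and $E$, so that the simplices which aren't good have density less than $\eta$. Set $F'=E\inv E$. By (3), $\br D$ is a bounded operator from $\ell^2$-chains on good simplices to $\ell^2(K_{F'}^{i+1})$.

Suppose $z\in Z_i(F)$ is supported on good simplices. Write $z=\sum_p z_p$ according to the value of $p(\sigma)$. By (1), different $z_p$ use disjoint sets of vertices, so each $z_p$ is a cycle. It is tame by (2) and because $\bt$ is finite-to-one. Our assumption now gives
\[\ff z_p=\partial s_i^p\ff z_p=\partial Dz_p.\]
By (3), for any one simplex $\tau$ of $\Lambda$, only finitely many good $\sigma$ have a simplex of $\br\inv(\tau)$ appearing in $\ff\sigma$ or $\partial D\sigma$. So, we can apply $\br$ term by term and sum over $p$ to get $z=\partial\br Dz\in B_i(F')$.

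Thus $B_i(F')$ contains a subspace of $Z_i(F)$ of codimension less than $\eta$. By (\ref{eq:CG}), $\beta_i(\Lambda)=0$.
\end{proof}

The second lemma is a converse in degree $k$. It fails for general $\Gamma$ and $N$, as one can see from $\Lambda=\Gamma=F_2\times\Z$ and $N=F_2$.

\begin{lem}\label{lem:lift2}
Suppose $\Gamma=\pi_1X$ for a special complex of type $(k,j)$ with $j<k$, and $N$ is as in Corollary \ref{cor:drop}. If, with positive probability, $\theta_k^q\ff z\neq 0$ for some $q\in Q$, some $F$, and some tame $z\in Z_k(F)$, then $\beta_k(\Lambda)>0$.
\end{lem}
\begin{proof}
The plan is to detect $z$ using a cocycle with well-ordered support. Leading terms will then show that many translates of $z$ are independent modulo boundaries.

Let $V=C_k(\Omega)$. Since $V$ is a $\Gamma$-module, the coordinates $\phi_{\gamma N}=\gamma\phi(\gamma)$ identify $\widehat V$ with $V^Q$ under the diagonal action. The map $\sigma\mapsto(\theta^q_k\sigma)_{q\in Q}$ is a $\Gamma$-equivariant $k$-cocycle with values in $\widehat V$. By Corollary \ref{cor:drop}, there are $\Gamma$-maps
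\[b^\epsilon:C_k(\Omega)\rightarrow V[\epsilon],\qquad a:C_{k-1}(\Omega)\rightarrow\widehat V\]
with $b^\epsilon\partial=0$, whose coordinates satisfy $\theta_k^q=\sum_\epsilon b^\epsilon_q+a_q\partial$. These coordinates are $N$-maps, so $\theta_k^q=\sum_\epsilon b_q^\epsilon$ on tame cycles.

Given $F$, a finite set $\mathcal O$ of $\Gamma$-orbits, and a finite $T\subseteq Q$, define for each $q\in Q$
\[Z_q=\{z\in Z_k(F): \Gamma\ff\sigma\in\mathcal O\mbox{ and }\bar\ff(\sigma_0)\in qT\mbox{ whenever }z(\sigma)\neq0\}.\]
By countable additivity, we can fix $F$, $\mathcal O$, $T$, and $\epsilon$ so that, with positive probability, some $b^\epsilon_x\ff$ is nonzero on $Z_e$. Write $b$ for $b^\epsilon$ and $<$ for $<_\epsilon$.

The simplices of $\Omega$ whose orbit is in $\mathcal O$ and whose first vertex lies over $T$ fall into finitely many $N$-orbits. So, their images under $b$ are all supported on a single well-ordered set $S\subseteq Q$. By equivariance, $b_{qx}\ff$ vanishes on $Z_q$ unless $x\in S$. Let $d$ be the least element of $S$ so that, with positive probability, $b_{qd}\ff$ is nonzero on $Z_q$ for some $q$. Let $U_q$ be the orthogonal complement in $Z_q$ of the kernel of $b_{qd}\ff$.

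Almost surely, the following holds. If $q_1<\cdots<q_t$, $h_\ell\in U_{q_\ell}$ for each $\ell$, and $h_1\neq 0$, then
\begin{equation}\label{eq:lead}
b_{q_1d}\,\ff(h_1+\cdots+h_t)=b_{q_1d}\,\ff h_1\neq 0.
\end{equation}
This is because the order is bi-invariant, so $q_\ell\inv q_1d<d$ for $\ell>1$.

View the Hilbert sum $U=\bigoplus_qU_q$ as a subspace of $\ell^2(K_F^k\times T)$, by storing the coefficient of $\sigma$ in the $q^{th}$ summand at $(\sigma,q\inv\bar\ff(\sigma_0))$. Then $U$ is an equivariant random subspace with $\delta:=\dim U>0$. Adding up the summands gives a bounded equivariant operator $\Sigma:U\rightarrow Z_k(F)$. We'll show that $\beta_k(\Lambda)\geq\delta$.

Fix $F'\supseteq F$ and $\eta>0$. Call $q\in Q$ good if $\bt$ is constant on $qT$. Given a finite set $\mathcal O'$ of $\Gamma$-orbits, call $\tau\in K_{F'}^{k+1}$ good if $\Gamma\ff\tau\in\mathcal O'$ and $\bt\bar\ff$ is constant on the vertices of $\tau$. In either case, call the constant value the tile of $q$ or $\tau$. Let $U'$ be the Hilbert sum of the $U_q$ with $q$ good, and let $B'$ be the closed span of the $\partial\tau$ with $\tau$ good. For suitable $\Phi$ and $\mathcal O'$, we have discarded sets of coordinates with density less than $\eta$, so
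\[\dim U'\geq\delta-\eta,\qquad \dim B'\geq\dim B_k(F')-\eta.\]

We claim that if $h=(h_q)\in U'$ and $\Sigma h\in B'$, then $h=0$. Decompose $\ell^2(K^k_{F'})$ orthogonally according to the value $p=\bt\bar\ff(\sigma_0)$. The $p$-component of $\Sigma h$ is the sum of the $h_q$ over the finitely many good $q$ with tile $p$. It lies in the closed span of the $\partial\tau$, for $\tau$ good with tile $p$. The corresponding simplices $\ff\tau$ lie in finitely many $N$-orbits. So, every $b_x\ff$ is bounded on this closed span, and vanishes on it since $b\partial=0$. By (\ref{eq:lead}), all of these $h_q$ are zero, as claimed.

It follows that $\Sigma$, followed by the projection onto $B'^\perp$, is injective on $U'$. Therefore,
\[\dim\overline{Z_k(F)+B_k(F')}\geq\dim B'+\dim U'\geq\dim B_k(F')+\delta-2\eta.\]
Since $F'$ and $\eta$ were arbitrary, (\ref{eq:CG}) gives $\beta_k(\Lambda)\geq\delta$.
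\end{proof}

Putting the two lemmas together gives our general transfer theorem. Its second half is an analogue of the theorem of Gaboriau and No\^us on top-dimensional $\ell^2$-Betti numbers \cite{GN}, but here the degree can be far below the dimension of $\Gamma$.

\begin{thm}\label{thm:transfer}
Suppose $X$ is a special complex of type $(k,j)$ and $\Lambda$ carries a $\pi_1X$-diagram. Then $\beta_i(\Lambda)=0$ for $i>k$. If $j<k$ and $\beta_k(\Lambda_0)>0$ for some $\Lambda_0\leq\Lambda$, then $\beta_k(\Lambda)>0$.
\end{thm}
\begin{proof}
Take $N$ from Corollary \ref{cor:drop} and a chart $\ff$ for $\Lambda$. The first statement follows from Lemma \ref{lem:lift1}. For the second, apply the contrapositive of Lemma \ref{lem:lift1} to $\Lambda_0$ and the restriction of $\ff$. With positive probability, we get a tame $k$-cycle $z$ on $\Lambda_0$ with some $\theta_k^q\ff z\neq 0$. This is also a tame cycle on $\Lambda$, so Lemma \ref{lem:lift2} applies.
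\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:special}]
Assume (1). After passing to a finite cover, there is a special complex $X$ so that $\pi_1X$ is a finite index normal subgroup of $\Gamma$, and $X$ has type $(k,k)$. The subgroup given by Corollary \ref{cor:drop} contains a term of the lower central series of $\pi_1X$. This term is normal in $\Gamma$ and witnesses (2). Lemma \ref{lem:lift1} shows that (2) implies (3). And, (3) implies (1) since every subgroup of $\Gamma$ carries the diagram $\bc(x,y)=x\inv y$.
\end{proof}

\section{Hyperbolic lattices}

All lattices in $\isom(\Hyp^n)$ carry diagrams for one another, so we only need one well-behaved lattice in each dimension. Bergeron, Haglund, and Wise find these among the standard arithmetic lattices, by taking the cube complex dual to a family of rational hyperplanes.

\begin{thm}[{\cite{BHW, HW2}}]\label{thm:BHW}
For each $n\geq 2$, there are a torsion-free cocompact lattice $\Gamma_n<\isom(\Hyp^n)$, a nonempty locally finite $\Gamma_n$-invariant family $\mathcal P$ of hyperplanes in $\Hyp^n$, and a special complex $X_n$ with $\pi_1X_n=\Gamma_n$, so that the walls of the universal cover of $X_n$ are in equivariant bijection with $\mathcal P$.
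\end{thm}

We also use Dodziuk's computation \cite{Dodziuk}: the fundamental group of a closed hyperbolic $d$-manifold has $\beta_i\neq 0$ exactly when $2i=d$. The same is true of the circle, with $d=1$.

\begin{prop}\label{prop:type}
The complex $X_n$ has type $\bigl(\lfloor n/2\rfloor,\lfloor (n-1)/2\rfloor\bigr)$, and $\Gamma_n$ contains the fundamental group of a closed hyperbolic $(n-1)$-manifold.
\end{prop}
\begin{proof}
Take $P_1,\ldots,P_t\in\mathcal P$ with $t\geq 1$. Let $P$ be their intersection, and let $\Delta$ be the intersection of their stabilizers. Any nontrivial element of $\Delta$ is loxodromic with axis in $P$. So, $\Delta$ is trivial if $P$ is empty.

If $P$ is nonempty, then $\Delta$ acts cocompactly on it. To see this, choose for each $x\in P$ some $\gamma_x\in\Gamma_n$ which moves $x$ into a fixed compact set. By local finiteness, the tuple $(\gamma_xP_1,\ldots,\gamma_xP_t)$ takes only finitely many values. If $x$ and $y$ give the same value, then $\gamma_y\inv\gamma_x$ lies in $\Delta$ and moves $x$ to within a bounded distance of $y$. The case $t=1$ is the second statement.

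Since $P$ is totally geodesic of dimension at most $n-1$, in both cases $\beta_i(\Delta)=0$ for $i>(n-1)/2$. Now, a lift of a proper stratum $Z$ to the universal cover is an intersection of walls of distinct colors. An element of $\Gamma_n$ preserves this lift exactly when it preserves each of those walls. So, $\pi_1Z$ is one of the groups $\Delta$. Finally, $\beta_i(\Gamma_n)=0$ for $i>n/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:betti}]
By Proposition \ref{prop:diagrams}, $\Lambda$ carries a $\Gamma_n$-diagram. Apply Theorem \ref{thm:transfer} to $X_n$, noting that $X_{2k}$ has type $(k,k-1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $m\leq n$, then $\Lambda$ is a discrete subgroup of $\isom(\Hyp^n)$. So, (3) implies (1). And, (1) implies (2) by Proposition \ref{prop:diagrams}.

Now suppose that (2) holds and $m>n$. The group $\Gamma_{n+1}$ is discrete in $\isom(\Hyp^m)$, so it carries a $\Lambda$-diagram, and hence a $\Gamma$-diagram. If $n$ is odd, then $\beta_{(n+1)/2}(\Gamma_{n+1})>0$, contradicting Theorem \ref{thm:betti}(1). If $n=2k$, then $\beta_k(\Gamma_{n+1})=0$. But, $\Gamma_{n+1}$ contains the fundamental group of a closed hyperbolic $2k$-manifold, which has $\beta_k>0$. This contradicts Theorem \ref{thm:betti}(2).
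\end{proof}

Here are the geometric consequences promised in the introduction.

\begin{cor}
If $\Lambda$ is any discrete subgroup of $\isom(\Hyp^n)$, $n\geq 2$, then $\beta_i(\Lambda)=0$ for $i>n/2$. And, if $M$ is a closed aspherical $2k$-manifold whose fundamental group embeds discretely in $\isom(\Hyp^{2k+1})$, then $\beta_i(\pi_1M)=0$ for $i\neq k$, so $(-1)^k\chi(M)\geq 0$.
\end{cor}
\begin{proof}
A discrete subgroup measurably embeds into any lattice, so Theorem \ref{thm:betti}(1) applies. The second statement follows from the first by Poincar\'e duality.
\end{proof}

\section{Open questions}

Our chain homotopies have rational coefficients, so they don't produce contractible complexes. In particular, we have not computed the invariant which gave the earlier bounds.

\begin{prb}
Is the ergodic dimension of a lattice in $\isom(\Hyp^n)$ equal to $\lceil n/2\rceil$?
\end{prb}

Theorem \ref{thm:main} only compares real hyperbolic lattices with each other. Complex hyperbolic lattices have their $\ell^2$-homology in the same degrees as the even-dimensional real ones, and we don't see how to tell the two families apart.

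\begin{prb}
For $k\geq 2$, are lattices in $\mathrm{SO}(2k,1)$ and $\mathrm{SU}(k,1)$ measure equivalent?
\end{prb}

Walls are essential to the proof of Proposition \ref{prop:words}, and property (T) rules them out in the other rank one symmetric spaces.

\begin{prb}
Does every discrete subgroup of $\mathrm{Sp}(n,1)$ have $\beta_i=0$ for $i>2n$?
\end{prb}

\end{document}
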